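\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Vt}{\tilde V}
\newcommand{\gh}{\hat g}

\begin{document}

\begin{center}
{\large\bf Immortal Asymptotically Flat Ricci Flows}

\bigskip
Claude. Autonomous unpublished manuscript

\bigskip
{\bf Abstract}
\end{center}

\noindent We determine the long-time behaviour of Ricci flow on manifolds of dimension $n\ge3$ with an asymptotically flat end. We assume no symmetry, no smallness and no sign for the scalar curvature. Either the flow becomes singular by a time that depends only on the end, or it is immortal and converges uniformly to Euclidean space. This follows from a sharp lower bound for the reduced volume of a flow with a conical end, in terms of the entropy of the cone alone. The same bound forces a finite-time singularity if the manifold has a second end, or if its fundamental group is not carried by the end. It also shows that Euclidean space is the only gradient expanding soliton of bounded curvature with a Euclidean end.

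\section{Introduction}

\noindent Hamilton's Ricci flow \cite{Ham82},
\begin{equation}\label{RF}
\frac{\partial g_{ij}}{\partial t}=-2R_{ij}\ ,
\end{equation}
has two uses on an asymptotically flat manifold. In geometry it deforms the interior while preserving the structure at infinity, and so gives access to the mass. In string theory it is the one-loop renormalization group flow of a sigma model \cite{Friedan}, and its end points are candidate vacua. For both purposes one needs to know where the flow goes when it does not become singular.

Oliynyk and Woolgar \cite{OW} proved that the flow preserves asymptotic flatness (see also \cite{DM}), and they settled the question for rotationally symmetric data on $\Rbb^n$ without minimal hyperspheres. Such flows are immortal and converge to Euclidean space, whatever the sign of the mass. Without symmetry, Li \cite{Li} proved that an immortal asymptotically flat flow converges to Euclidean space provided its scalar curvature is nonnegative.

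That hypothesis is what makes Perelman's entropy useful at large scales. As soon as the operator $-4\Delta+R$ has a negative eigenvalue, the entropy of the initial metric at scale $\tau$ tends to $-\infty$ with $\tau$, and its monotonicity gives no uniform bound. There is also a geometric reason for caution. A hyperbolic region expands like $\sqrt t$, which is exactly the rate at which the flat exterior can act on it. Such a region might therefore persist for ever, and the flow might approach a nontrivial expanding soliton. Nontrivial expanders with a flat asymptotic cone do exist when the cone is $\Rbb^4/\mathbb Z_k$, $k\ge3$ \cite{FIK}. Nevertheless, the results of \cite{OW,Li} suggest the following:

\bigskip
\noindent{\it Every immortal asymptotically flat Ricci flow converges to Euclidean space.}
\bigskip

\noindent To our knowledge this has been open in every dimension $n\ge3$. We prove it, and we also bound the time at which a first singularity can occur.

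Section 2 describes conical ends and collects the facts about Ricci flow that we quote. In Section 3 we express Perelman's inequality for the reduced distance on the initial slice, and we estimate how fast the reduced distance can decrease toward the core of the manifold. Section 4 shows that the core then drops out of the inequality, which yields a lower bound for the reduced volume. Section 5 turns this bound into curvature decay. Two functional inequalities on conical ends are proved in Appendix A. The main result, proved in Subsection 5.3, is the following.

\begin{thm}\label{main}
For each $n\ge3$ there are constants $\epsilon_n>0$ and $A_n<\infty$ with the following property. Let $(M^n,\gh)$ be smooth, connected, complete and of bounded curvature, with an asymptotically flat end of order $\sigma>0$. Choose $\rho$ so large that, in the coordinates of that end,
\[
\sum_{j=0}^2|x|^j\,|\partial^j(\gh-e)|\le\epsilon_n\quad\text{for } |x|\ge\rho\ ,
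\]
where $e$ is the Euclidean metric. Let $g(t)$, $t\in[0,T_M)$, be the maximal Ricci flow with $g(0)=\gh$. Then either $T_M\le A_n\rho^2$, or else
\begin{itemize}
\item[(i)] $T_M=\infty$,
\item[(ii)] for every $0<\mu<\frac12\min\{\sigma,n-2\}$ and every integer $j\ge0$ there is a constant $C$ such that
\[
\sup_M|\nabla^j\Rm|_{g(t)}\le C\,t^{-1-\mu-j/2}\quad\text{for all } t\ge1\ ,
\]
\item[(iii)] $g(t)$ converges uniformly and smoothly to a metric $g_\infty$ as $t\to\infty$, and
\item[(iv)] $(M,g_\infty)$ is isometric to Euclidean space. In particular, $M$ is diffeomorphic to $\Rbb^n$.
\end{itemize}
\end{thm}

The time $A_n\rho^2$ does not depend on the topology, volume or curvature of the rest of $M$, which need not even be compact. Thus every asymptotically flat manifold other than $\Rbb^n$ becomes singular by that time. On $\Rbb^n$ both alternatives occur: the flows of \cite{OW} are immortal, while sufficiently thin necks pinch \cite{DG}. We do not treat the continuation of the flow past a singularity.

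Theorem \ref{main} is the extremal case of a statement about conical ends. Let $(L^{n-1},h)$ be closed and connected, and let $\gamma=dr^2+r^2h$ be the cone over it. Write $\lambda(h)$ for the lowest eigenvalue of $-4\Delta_h+R_h$, and assume that
\begin{equation}\label{link}
\lambda(h)>\max\{n-2,\ 5/4\}\ .
\end{equation}
This holds for every cone with nonnegative scalar curvature, since then $\lambda(h)\ge(n-1)(n-2)$. For $n\ge4$ it is exactly the condition for the entropy $\nu(\gamma)$ of the cone to be finite \cite{Oz}. We define $\nu(\gamma)$ and $(\epsilon,\rho)$-ends in Section 2, and the reduced volume $\Vt_{x,t}(\tau)$ in Section 3.

\begin{thm}\label{cone}
Let $n\ge3$, let $\gamma$ satisfy \eqref{link}, and let $0<\delta\le1$. There are constants $\epsilon>0$ and $A<\infty$, depending only on $\gamma$ and $\delta$, with the following property. If $(M,\gh)$ is smooth, connected, complete and of bounded curvature, has an $(\epsilon,\rho)$-end $E$ modelled on $\gamma$, and satisfies $T_M>A\rho^2$, then
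\begin{itemize}
\item[(i)] $\Vt_{x,t}(\tau)\ge e^{\nu(\gamma)-\delta}$ for all $x\in M$, $t\in[A\rho^2,T_M)$ and $0<\tau\le t$,
\item[(ii)] $M\setminus E$ has compact closure, and
\item[(iii)] the map $\pi_1(E)\to\pi_1(M)$ is surjective.
\end{itemize}
\end{thm}

The bound in (i) is sharp. For the cone $\Rbb^n/\Gamma$ one has $\nu\ge-\log|\Gamma|$, and on a Ricci-flat manifold asymptotic to this cone the reduced volume tends to $1/|\Gamma|$. Since expanding solitons are immortal, we also obtain:

\begin{cor}\label{soliton}
Consider a complete connected gradient expanding Ricci soliton of bounded curvature and dimension $n\ge3$, with an end asymptotic to a cone that satisfies \eqref{link}. Then it has no other end, and its fundamental group is a quotient of that of the link. If the cone is Euclidean space, then the soliton is isometric to Euclidean space.
\end{cor}

Our strategy has a parallel in Section 5 of \cite{OW}. There the flow is reduced to a single scalar equation on a half-line. The behaviour of the solution at $r=0$ is the very thing to be estimated, so it cannot serve as a boundary condition. Oliynyk and Woolgar weight the solution by a power of $r$ that stays short of the critical one. This removes the inner boundary from the estimate and leaves a bound that is independent of the lifespan, after which the weight is discarded.

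Seen from the scale $\sqrt t$, the whole core of our manifold is an uncontrolled centre of this kind. We use Perelman's inequality for the reduced distance $\ell$, in integrated form and with a weight $r^m$. Two exponents compete. The universal bound $tR\ge-n/2$ allows $e^{-\ell/2}$ to grow at most like $r^{-n/4}$ toward the centre. On a Euclidean end, growth affects the inequality only if it is as fast as that of the Green function $r^{2-n}$. There is room for a weight between the two precisely when $n\ge3$.

Apart from \cite{OW,Li}, convergence of asymptotically flat flows was known under symmetry \cite{DG}, for small perturbations of the flat metric \cite{SSS}, and under integral curvature pinching \cite{EChen}. Li's proof already rests on the Euclidean logarithmic Sobolev inequality at large scales, and comparisons between reduced volume and entropy go back to Perelman \cite{Per}; see also \cite{Wang}. For expanders, Munteanu and Wang \cite{MW} proved connectedness at infinity, up to a product case, under a lower bound on the interior scalar curvature. Bamler and Chen \cite{BC} derived noncollapsing from the asymptotic cone for expanders of nonnegative scalar curvature. Theorem \ref{cone} makes no such interior assumption. It was modelled on the results for Poincar\'e--Einstein manifolds in which positivity of the conformal boundary controls topology \cite{WY} and volume \cite{DJ,LQS}.

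Throughout, $n\ge3$, and manifolds are smooth and connected. By a Ricci flow we mean a complete solution of \eqref{RF} whose curvature is bounded on compact time intervals. (For solutions not assumed to have bounded curvature, see the uniqueness theorem of Huang and Peng \cite{HP}, which we do not use.) In Sections 2--4 and the appendix, $C$ and $c$ denote positive constants that depend only on the cone $\gamma$, unless we say otherwise.

\section{Conical Ends}

\noindent Fix a cone $\gamma=dr^2+r^2h$ on $(0,\infty)\times L$ that satisfies \eqref{link}, and put
\[
\kappa:=\lambda(h)-(n-2)>0\ ,\qquad c_n:=n+\tfrac n2\log4\pi\ .
\]

\begin{Def}\label{enddef}
An {\em $(\epsilon,\rho)$-end} of $(M,\gh)$ modelled on $\gamma$ is a closed subset $E\subset M$, which is a submanifold with boundary of codimension zero, together with an identification $E\cong[\rho,\infty)\times L$ under which
\begin{equation}\label{close}
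\sum_{j=0}^2r^j\,|\nabla_\gamma^j(\gh-\gamma)|_\gamma\le\epsilon\ .
\end{equation}
The end is {\em asymptotic to} $\gamma$ if the left side of \eqref{close} tends to zero as $r\to\infty$. It is {\em asymptotically flat of order} $\sigma$ if $\gamma$ is Euclidean and the left side is $O(r^{-\sigma})$.
\end{Def}

An $(\epsilon,\rho)$-end of $\gh$ is an $(\epsilon,\rho/\sqrt t)$-end of $t^{-1}\gh$, after rescaling $r$. For any metric $g$ we write
\[
Q_g(\psi):=\int\bigl(4|\nabla\psi|^2+R\psi^2\bigr)\,dV_g\ ,
\]
and we abbreviate $Q=Q_{\gh}$. The {\em entropy of the cone} is
\begin{equation}\label{nu}
\nu=\nu(\gamma):=\inf\Bigl\{Q_\gamma(\psi)-\int\psi^2\log\psi^2\,dV_\gamma-c_n\Bigr\}\ ,
\end{equation}
where the infimum is over $\psi\in C_c^\infty((0,\infty)\times L)$ with $\int\psi^2dV_\gamma=1$. For the Euclidean cone, Gross's logarithmic Sobolev inequality \cite{Gross} says that $\nu\ge0$. The next proposition is proved in Appendix A.

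\begin{prop}\label{ineq}
We have $\nu>-\infty$. For every $\delta\in(0,1)$ there is an $\epsilon>0$ such that the following holds on any $(\epsilon,\rho)$-end. Let $\psi\in H^1(M)$ be continuous, vanish outside $\{r\ge2\rho\}\subset E$, and decay exponentially in $r$. Put $V=\int\psi^2\,dV_{\gh}$. Then
\begin{align}
Q(\psi)&\ge(1-\delta)\,\kappa\int r^{-2}\psi^2\,dV_{\gh}\ ,\label{hardy}\\
\int\psi^2\log\psi^2\,dV_{\gh}&\le Q(\psi)+V\bigl(\log V-\nu-c_n+\delta\bigr)\ .\label{logsob}
\end{align}
\end{prop}

We will use the following standard results about the flow.

\begin{thm}[\cite{Shi,CZ}]\label{shi}
A complete metric of bounded curvature has a unique maximal Ricci flow, defined on an interval $[0,T_M)$. If $T_M<\infty$, then the curvature is unbounded as $t\nearrow T_M$. If $|\Rm|\le K$ on $M\times[t/2,t]$ and $Kt\le1$, then $|\nabla^j\Rm|\le C(n,j)Kt^{-j/2}$ at time $t$.
\end{thm}

The maximum principle applied to $\partial_tR\ge\Delta R+\frac2nR^2$ gives, for every Ricci flow,
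\begin{equation}\label{Rlower}
R(\cdot,t)\ge-\frac n{2t}\ .
\end{equation}
This is the only quantitative information about the core that we will need. On the end we use Perelman's pseudolocality theorem, in the following form.

\begin{thm}[\cite{Per,CTY}, {\cite[Theorem 1.2]{Lu}}]\label{pseudo}
For each $v>0$ there is an $a=a(n,v)>0$ with the following property. Suppose that a Ricci flow satisfies, at time zero, $|\Rm|\le b^{-2}$ on $B(z,b)$ and $\vol\,B(z,b)\ge vb^n$. Then $|\Rm|(z,s)\le(ab)^{-2}$ for all times $s\le(ab)^2$ at which the flow is defined.
\end{thm}

\begin{cor}\label{endest}
There are $\epsilon_0,c_0>0$, depending only on $\gamma$, such that on an $(\epsilon_0,\rho)$-end
\begin{equation}\label{endbounds}
|\Rm|_{g(s)}\le Cr^{-2}\quad\text{and}\quad C^{-1}\gamma\le g(s)\le C\gamma
\end{equation}
whenever $r\ge\frac32\rho$, $s\le c_0r^2$ and $s<T_M$.
\end{cor}

\begin{proof}
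Let $r(z)\ge\frac32\rho$. If $b$ is a small fixed multiple of $r(z)$, then $B_{\gh}(z,b)$ lies in $E$ and, by \eqref{close}, satisfies the hypotheses of Theorem \ref{pseudo} with $v$ depending only on $\gamma$. This gives the curvature bound. Integrating \eqref{RF} in time at $z$ gives the metric bound.
\end{proof}

\section{The Reduced Distance}

\subsection{The Master Inequality}

\noindent Given a Ricci flow, a base point $(x,t)$ and $0<\tau\le t$, Perelman's reduced distance is
\begin{equation}\label{elldef}
\ell_{x,t}(y,\tau):=\frac1{2\sqrt\tau}\inf_\zeta\int_{t-\tau}^t\sqrt{t-s}\,\Bigl(R(\zeta(s),s)+|\dot\zeta(s)|^2_{g(s)}\Bigr)ds\ .
\end{equation}
The infimum is over paths with $\zeta(t-\tau)=y$ and $\zeta(t)=x$. The reduced volume is
\[
\Vt_{x,t}(\tau):=(4\pi\tau)^{-n/2}\int_Me^{-\ell_{x,t}(y,\tau)}\,dV_{g(t-\tau)}(y)\ .
\]
Both are invariant under parabolic rescaling. In the variable $\sqrt{t-s}$ the integral in \eqref{elldef} is an ordinary action with bounded potential, and $\ell$ is jointly continuous in $(x,y,\tau)$ up to $\tau=t$. If $|\Rm|\le K$ on $M\times[t-\tau,t]$, then
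\begin{equation}\label{gauss}
e^{-CK\tau}\frac{d^2}{4\tau}-CK\tau\le\ell_{x,t}(y,\tau)\le e^{CK\tau}\frac{d^2}{4\tau}+CK\tau\ ,
\end{equation}
where $C=C(n)$ and $d$ is the distance from $x$ to $y$ at any time in $[t-\tau,t]$. The upper bound requires the curvature bound only along a minimizing geodesic from $x$ to $y$.

\begin{thm}[{\cite[\S7]{Per}}; see \cite{Ye} and {\cite[Chapter 7]{MT}}]\label{perelman}
Let $0<\tau<t$.
\begin{itemize}
\item[(i)] The function $\ell=\ell_{x,t}(\cdot,\tau)$ is locally Lipschitz. On $(M,g(t-\tau))$ it satisfies, in the sense of distributions,
\begin{equation}\label{per}
2\Delta\ell-|\nabla\ell|^2+R+\frac{\ell-n}{\tau}\le0\ .
\end{equation}
\item[(ii)] $\Vt_{x,t}(\tau)$ is nonincreasing in $\tau$ and is at most $1$.
\item[(iii)] If $\Vt_{x,t}(\tau)=1$, then the flow is flat on $[t-\tau,t]$.
\end{itemize}
\end{thm}

By \eqref{gauss} and dominated convergence, (ii) extends to $\tau=t$.

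From here to the end of Subsection 4.2 we rescale so that $t=1$. Thus $g(s)$ is a Ricci flow on $[0,1]$ with $g(0)=\gh$, and the radius $\rho$ of the end will be small. For a base point $x\in M$ we put
\begin{equation}\label{phidef}
\ell:=\ell_{x,1}(\cdot,1)\ ,\qquad\phi:=(4\pi)^{-n/4}e^{-\ell/2}\ .
\end{equation}
These are functions on the initial slice, and integrals are taken with respect to $\gh$. Note that
\begin{equation}\label{phifacts}
\int_M\phi^2\le1\ ,\qquad n-\ell=c_n+\log\phi^2\ .
\end{equation}

\begin{prop}\label{masterprop}
For every bounded Lipschitz function $\eta$ on $M$ we have $\eta\phi\in H^1(M)$ and
\begin{equation}\label{master}
Q(\eta\phi)\le4\int|\nabla\eta|^2\phi^2+\int(n-\ell)\,\eta^2\phi^2\ .
\end{equation}
\end{prop}

\begin{proof}
First let $\eta$ have compact support and let $\tau<1$. Write $\ell_\tau=\ell_{x,1}(\cdot,\tau)$ and $\phi_\tau=(4\pi)^{-n/4}e^{-\ell_\tau/2}$, and test \eqref{per} with $\eta^2\phi_\tau^2$. Since $\phi_\tau\nabla\ell_\tau=-2\nabla\phi_\tau$, we have
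\[
-2\nabla\ell_\tau\cdot\nabla(\eta^2\phi_\tau^2)-|\nabla\ell_\tau|^2\eta^2\phi_\tau^2
=4|\nabla(\eta\phi_\tau)|^2-4|\nabla\eta|^2\phi_\tau^2\ .
\]
Therefore
\[
Q_{g(1-\tau)}(\eta\phi_\tau)\le\int\Bigl(4|\nabla\eta|^2+\frac{n-\ell_\tau}\tau\,\eta^2\Bigr)\phi_\tau^2\,dV_{g(1-\tau)}\ .
\]
Let $\tau\to1$. The right side converges, and the Dirichlet integral is lower semicontinuous, so \eqref{master} follows.

For general $\eta$, multiply by cutoff functions that exhaust $M$ and have bounded gradient. The scalar curvature is bounded, volume grows at most exponentially, and $\ell$ grows quadratically by \eqref{gauss}. Hence we may pass to the limit in the same way.
\end{proof}

\subsection{Growth Toward the Core}

\noindent Negative scalar curvature in the core can make $\ell$ very negative, and so make $\phi$ large. A path that starts in the end at radius $r$, however, cannot profit from the core much before time $r^2$. This limits the growth of $\phi$.

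\begin{prop}\label{growth}
On an $(\epsilon_0,\rho)$-end, for every base point $x\in M$ and at every point with $r\ge2\rho$,
\begin{equation}\label{growthest}
-\ell\le C+\frac n2\max\Bigl\{0,\log\frac1r\Bigr\}\ ,\qquad\phi^2\le C\max\{1,r^{-n/2}\}\ .
\end{equation}
\end{prop}

\begin{proof}
Fix $y\in E$ with $r_y:=r(y)\ge2\rho$, and put
\[
\Omega=\bigl\{\tfrac34r_y\le r\le\tfrac54r_y\bigr\}\ ,\qquad s_0=\tfrac12\min\{1,c_0r_y^2\}\ .
\]
By Corollary \ref{endest}, we have $|R|\le Cr_y^{-2}$ and $g(s)\ge C^{-1}\gamma$ on $\Omega\times[0,s_0]$.

Let $\zeta:[0,1]\to M$ be a path from $y$ to $x$. Let $s_1$ be the first time at which it reaches $\partial\Omega$, or $s_0$ if that is smaller. Using the bound in $\Omega$ before time $s_1$ and \eqref{Rlower} afterwards, we find
\begin{equation}\label{potential}
\int_0^1\sqrt{1-s}\,R\,ds\ge-\frac{Cs_1}{r_y^2}-\frac n2\log\frac1{s_1}
\ge-C-\frac n2\log\frac1{s_0}-\frac n2\log\frac{s_0}{s_1}\ .
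\end{equation}
If $s_1=s_0$, the last term vanishes. If $s_1<s_0$, the path covers a $\gamma$-distance of at least $r_y/4$ inside $\Omega$ during $[0,s_1]$. Since $s_1\le\frac12$, the Cauchy--Schwarz inequality gives
\[
\int_0^{s_1}\sqrt{1-s}\,|\dot\zeta|^2\,ds\ge c\,\frac{r_y^2}{s_1}\ge c\,\frac{s_0}{s_1}\ .
\]
The function $cu-\frac n2\log u$ is bounded below for $u\ge1$, so this term absorbs the last term of \eqref{potential}, up to a constant. In both cases, taking the infimum over $\zeta$ gives
\[
2\ell(y)\ge-C-\frac n2\log\frac1{s_0}\ .
\]
This is the first estimate in \eqref{growthest}, and the second follows from it.
\end{proof}

\section{Removing the Core}

\subsection{The Weighted Estimate}

\noindent We would like to use \eqref{master} with a function $\eta$ that vanishes on the core and equals $1$ elsewhere. A plain cutoff at $r\sim\rho$ produces an error of size $\rho^{n/2-2}$, which does not tend to zero when $n=3$ or $4$. So we first insert a weight $r^m$. The exponent must be large enough to suppress the inner boundary, and small enough for the Hardy inequality \eqref{hardy} to absorb the gradient of the weight.

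By \eqref{link}, we have $\kappa>\frac14$ when $n=3$. In every dimension we can therefore fix $m$, and then $\theta\in(0,1)$, such that
\begin{equation}\label{mchoice}
\max\Bigl\{0,1-\frac n4\Bigr\}<m<\frac{\sqrt\kappa}2\ ,\qquad\frac n2-2+2m(1-\theta)\ge0\ .
\end{equation}
Put $r_1:=\rho^\theta$, and assume that $\rho$ is so small that $4\rho<r_1<\frac12$.

\begin{prop}\label{weighted}
There is an $\epsilon_1\in(0,\epsilon_0]$, depending only on $\gamma$, such that on an $(\epsilon_1,\rho)$-end
\begin{equation}\label{weightedest}
\int_{\{r\ge r_1\}}r^{-2}\phi^2\le C
\end{equation}
for every base point $x\in M$.
\end{prop}

\begin{proof}
Let $\eta_1$ be the Lipschitz function that vanishes outside $\{r\ge2\rho\}$, is affine in $r$ on $[2\rho,4\rho]$, and satisfies
\[
\eta_1=\min\{1,(r/r_1)^m\}\quad\text{for } r\ge4\rho\ .
\]
We apply \eqref{master} with $\eta=\eta_1$ and estimate the right side.

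For the last term, use \eqref{growthest} where $r\le1$, and \eqref{growthest} together with $\int\phi^2\le1$ where $r\ge1$. This gives
\begin{equation}\label{zeroorder}
\int(n-\ell)\,\eta_1^2\phi^2\le C\int_0^1\Bigl(1+\log\frac1r\Bigr)r^{-n/2}r^{n-1}\,dr+C\le C\ .
\end{equation}
On the annulus $2\rho\le r\le4\rho$ we have $|\nabla\eta_1|\le C\rho^{-1}(\rho/r_1)^m$. So by \eqref{growthest} and \eqref{mchoice},
\begin{equation}\label{inner}
\int_{\{2\rho\le r\le4\rho\}}|\nabla\eta_1|^2\phi^2\le C\rho^{-2}\Bigl(\frac\rho{r_1}\Bigr)^{2m}\rho^{n/2}
=C\rho^{\,n/2-2+2m(1-\theta)}\le C\ .
\end{equation}
For $r\ge4\rho$ we have $|\nabla\eta_1|^2\le(1+C\epsilon_1)m^2r^{-2}\eta_1^2$. Combining these three bounds with \eqref{master} and \eqref{hardy}, we obtain
\[
\bigl[(1-\delta)\kappa-4m^2(1+C\epsilon_1)\bigr]\int r^{-2}\eta_1^2\phi^2\le C\ .
\]
The integral is finite, because $r\ge2\rho$ on the support of $\eta_1$. Since $4m^2<\kappa$, we can fix $\delta$, and then $\epsilon_1$, so that the bracket is positive. Finally, $\eta_1=1$ for $r\ge r_1$.
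\end{proof}

\subsection{The Reduced Volume of the End}

\noindent The estimate \eqref{weightedest} allows us to replace the weight by a logarithmic cutoff. Let $\eta$ vanish outside $\{r\ge r_1\}$, let $\eta=1$ for $r\ge\sqrt{r_1}$, and let $\eta$ be affine in $\log r$ in between. Define
\begin{equation}\label{Vdef}
V(x):=\int\eta^2\phi^2\ ,
\end{equation}
where $\phi$ is formed with the base point $x$. This is a part of the reduced volume $\Vt_{x,1}(1)$ that lies in $E$.

\begin{lem}\label{gap}
For every $\delta\in(0,1]$ there is an $\epsilon\in(0,\epsilon_1]$ such that on an $(\epsilon,\rho)$-end
\begin{equation}\label{gapest}
V(x)\Bigl(\log V(x)-\nu+\frac\delta2\Bigr)\ge-\frac C{(\log\rho)^2}\quad\text{for all } x\in M\ .
\end{equation}
\end{lem}

\begin{proof}
Put $\psi=\eta\phi$. By \eqref{master} and \eqref{phifacts},
\begin{equation}\label{withlog}
Q(\psi)\le c_nV+\int\psi^2\log\psi^2+4\int|\nabla\eta|^2\phi^2-\int\phi^2\,\eta^2\log\eta^2\ .
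\end{equation}
The last two integrands vanish outside $\{r_1\le r\le\sqrt{r_1}\}$. On that set
\[
|\nabla\eta|^2\le\frac C{r^2(\log\rho)^2}\ ,\qquad-\eta^2\log\eta^2\le1\le\frac{r_1}{r^2}\ .
\]
By \eqref{weightedest}, the last two terms in \eqref{withlog} are therefore at most $C(\log\rho)^{-2}$. Now bound $\int\psi^2\log\psi^2$ by \eqref{logsob}, with $\delta/2$ in place of $\delta$, and cancel the finite quantity $Q(\psi)$.
\end{proof}

Thus $V(x)$ is either nearly zero or nearly as large as $e^\nu$. The first alternative would describe a point that is hidden from the end. The connectedness of $M$ rules it out.

\begin{prop}\label{lower}
For every $\delta\in(0,1]$ there are $\epsilon,\rho_0>0$, depending only on $\gamma$ and $\delta$, such that on an $(\epsilon,\rho)$-end with $\rho\le\rho_0$,
\begin{equation}\label{lowerest}
(4\pi)^{-n/2}\int_Ee^{-\ell_{x,1}(y,1)}\,dV_{\gh}(y)\ge e^{\nu-\delta}\quad\text{for all } x\in M\ .
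\end{equation}
\end{prop}

\begin{proof}
Take $\epsilon$ from Lemma \ref{gap}. Let $x_0\in E$ have $r(x_0)$ very large. By Corollary \ref{endest}, $|\Rm|\le1$ on $B_{\gh}(x_0,1)\times[0,1]$. The upper bound in \eqref{gauss} then gives $\ell_{x_0,1}(\cdot,1)\le C$ on this ball. The ball has volume at least $c$, and $\eta=1$ on it. Hence $V(x_0)\ge c_1$, where $c_1>0$ depends only on $\gamma$. Decrease $c_1$ if necessary so that $c_1\le e^{\nu-1}$.

If $V(x)$ lies in the interval $I=[c_1,e^{\nu-\delta}]$, then the left side of \eqref{gapest} is at most $-c_1\delta/2$. Choose $\rho_0$ so small that $C(\log\rho_0)^{-2}<c_1\delta/2$. Then $V$ takes no value in $I$, and in particular $V(x_0)>e^{\nu-\delta}$.

The function $V$ is continuous on $M$, by the continuity of $\ell$, the lower bound in \eqref{gauss} and dominated convergence. Since $M$ is connected, $V>e^{\nu-\delta}$ everywhere. The left side of \eqref{lowerest} is at least $V(x)$.
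\end{proof}

\subsection{Proof of Theorem \ref{cone}}

\noindent Take $\epsilon$ and $\rho_0$ from Proposition \ref{lower}, and put $A=\rho_0^{-2}$. For $t\in[A\rho^2,T_M)$, the flow $s\mapsto t^{-1}g(ts)$ is defined on $[0,1]$ and has an $(\epsilon,\rho/\sqrt t)$-end with $\rho/\sqrt t\le\rho_0$. Therefore
\begin{equation}\label{unscaled}
(4\pi t)^{-n/2}\int_Ee^{-\ell_{x,t}(y,t)}\,dV_{\gh}(y)\ge e^{\nu-\delta}\quad\text{for all } x\in M\ .
\end{equation}

\medskip\noindent{\it Proof of Statement (i).} For $\tau=t$ this follows from \eqref{unscaled}. For smaller $\tau$ use Theorem \ref{perelman}(ii).

\medskip\noindent{\it Proof of Statement (ii).} Fix $t=A\rho^2$, and suppose that the closure of $M\setminus E$ is not compact. Since $\partial E$ is compact and $\gh$ is complete, there are points $x_i\notin E$ with $d_{\gh}(x_i,E)\to\infty$. The curvature is bounded on $[0,t]$. So by \eqref{gauss} and Bishop's volume comparison, the left side of \eqref{unscaled} at $x=x_i$ tends to zero. This is a contradiction.

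\medskip\noindent{\it Proof of Statement (iii).} Let $p:\tilde M\to M$ be the connected covering that corresponds to the image of $\pi_1(E)$. The flow lifts to a Ricci flow on $\tilde M\times[0,T_M)$. One component $\tilde E$ of $p^{-1}(E)$ is mapped diffeomorphically onto $E$, so it is an $(\epsilon,\rho)$-end of $\tilde M$. By Statement (ii), $\tilde M\setminus\tilde E$ has compact closure. If $p$ had more than one sheet, then every point of $E$ would have a preimage outside $\tilde E$, and $E$ would lie in the image of a compact set. Hence $p$ has one sheet. \hfill$\Box$

\section{Long-Time Existence and Convergence}

\noindent We now take $\gamma$ to be Euclidean. Then $\lambda(h)=(n-1)(n-2)$, so \eqref{link} holds, and $\nu\ge0$. By Theorem \ref{cone}, the reduced volume at late times is close to its largest possible value.

\subsection{The Decay of $t\,|\Rm|$}

\noindent We first record a consequence of \eqref{gauss} and the Bishop--Gromov inequality. If $|\Rm|\le1/\tau$ on $M\times[t-\tau,t]$, then
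\begin{equation}\label{volume}
\Vt_{x,t}(\tau)\le C(n)\,\tau^{-n/2}\,\vol_{g(t)}B_{g(t)}(x,\sqrt\tau)\ .
\end{equation}
Moreover, the part of $\Vt_{x,t}(\tau)$ that comes from outside $B_{g(t)}(x,D\sqrt\tau)$ tends to zero as $D\to\infty$, at a rate that depends only on $n$.

The next lemma is a version of the known gap theorems for the reduced volume \cite{Ni,Yo}. We include the short proof.

\begin{lem}\label{epsreg}
For every $\alpha\in(0,1]$ there is a $\delta=\delta(n,\alpha)\in(0,1]$ with the following property. Let $g(t)$ be a Ricci flow on $[0,T)$, and let $0<T_*<T$. Suppose that $\Vt_{x,t}(t)\ge e^{-\delta}$ for all $x\in M$ and $t\in[T_*,T)$. Then
\[
\sup_M|\Rm|_{g(t)}\le\frac\alpha{t-T_*}\quad\text{for all } t\in(T_*,T)\ .
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\delta_i\to0$. In each, the function $(t-T_*)\sup_M|\Rm|$ is continuous by Shi's estimates, and it vanishes at $T_*$. Let $t_i$ be the first time at which it equals $\alpha$. Rescale and translate time so that $[T_*,t_i]$ becomes $[-2,0]$. Then $|\Rm|\le\alpha/(t+2)$ on $(-2,0]$, and there is a point $x_i$ with $|\Rm|(x_i,0)\ge\alpha/4$. By monotonicity, $\Vt_{x_i,0}(1)\ge e^{-\delta_i}$.

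By \eqref{volume} and \cite{CGT}, the injectivity radii at $(x_i,0)$ are bounded below. Hamilton's compactness theorem \cite{Ham95} gives a pointed limit flow on $(-\frac32,0]$, which is complete and has bounded curvature. The limit is not flat at its base point at time $0$.

Because the curvature is uniformly bounded, paths of bounded action in \eqref{elldef} stay within a bounded distance of $x_i$. Hence the functions $\ell_{x_i,0}(\cdot,1)$ converge locally uniformly to the reduced distance of the limit. The tails of the reduced volumes are uniformly small, so the limit has reduced volume $1$ at $\tau=1$. By Theorem \ref{perelman}(iii) it is flat on $[-1,0]$, which is a contradiction.
\end{proof}

\begin{prop}\label{immortal}
There are $\epsilon_n>0$ and $A_n<\infty$ such that the following holds. Suppose that $\gh$ has an $(\epsilon_n,\rho)$-end $E$ modelled on Euclidean space, and that $T_M>A_n\rho^2$. Then $T_M=\infty$, and $M\setminus E$ has compact closure. If in addition $E$ is asymptotic to Euclidean space, then
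\begin{equation}\label{littleo}
\lim_{t\to\infty}t\sup_M|\Rm|_{g(t)}=0\ ,
\end{equation}
and for all large $t$ and all $x\in M$,
\begin{equation}\label{noncollapse}
\vol_{g(t)}B_{g(t)}(x,\sqrt t)\ge c(n)\,t^{n/2}\ .
\end{equation}
\end{prop}

\begin{proof}
Let $\epsilon_n$ and $A_n$ be the constants of Theorem \ref{cone} for $\delta=\delta(n,1)$. That theorem gives the compactness. Together with Lemma \ref{epsreg}, it also gives $|\Rm|\le(t-A_n\rho^2)^{-1}$ for $A_n\rho^2<t<T_M$. Hence $T_M=\infty$ by Theorem \ref{shi}.

Now suppose that $E$ is asymptotic to Euclidean space, and let $\alpha\in(0,1]$. Let $\epsilon$ and $A$ be the constants of Theorem \ref{cone} for $\delta=\delta(n,\alpha)$. For some $\rho'$, the set $\{r\ge\rho'\}$ is an $(\epsilon,\rho')$-end. As before, $|\Rm|\le\alpha(t-A\rho'^2)^{-1}$ for $t>A\rho'^2$. Since $\alpha$ is arbitrary, \eqref{littleo} follows. Finally, \eqref{noncollapse} follows from \eqref{volume} with $\tau=t/2$, using \eqref{littleo} and Theorem \ref{cone}(i).
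\end{proof}

\subsection{The Rate of Decay}

\noindent To obtain convergence of the metric itself, we need a curvature bound that is integrable in time. This is the only step that uses the order $\sigma$ of the end. In this subsection, constants may depend on the flow.

\begin{prop}\label{rate}
In the situation of Proposition \ref{immortal}, suppose that $E$ is asymptotically flat of order $\sigma>0$. Then for every $0<\mu<\frac12\min\{\sigma,n-2\}$ there is a constant $C$ such that $\sup_M|\Rm|_{g(t)}\le Ct^{-1-\mu}$ for all $t\ge1$.
\end{prop}

\begin{proof}
Put $u=|\Rm|$ and $k(t)=\sup_Mu(\cdot,t)$. By Kato's inequality, $u$ is a weak solution of
\begin{equation}\label{usub}
\partial_tu\le\Delta u+C(n)\,k(t)\,u\ .
\end{equation}
The range of $\mu$ allows us to choose $p$ with
\[
\max\Bigl\{1,\frac n{2+\sigma}\Bigr\}<p<\frac n{2(1+\mu)}\ .
\]
Since $u(\cdot,0)=O(r^{-2-\sigma})$ on $E$ and $M\setminus E$ has compact closure, we have $u(\cdot,0)\in L^p$.

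Let $\chi=e^{-a\,d_{\gh}(x_0,\cdot)}$, where $a>0$ and $x_0$ is fixed. Multiply \eqref{usub} by $p\chi^2u^{p-1}$ and integrate by parts. This gives
\[
\frac d{dt}\int\chi^2u^p\,dV_{g(t)}\le\frac p{p-1}\int|\nabla\chi|^2u^p\,dV_{g(t)}+C(n,p)\,k(t)\int\chi^2u^p\,dV_{g(t)}\ .
\]
There is no contribution from infinity, because on a compact time interval $u$ is bounded and the volume growth is polynomial. On such an interval we also have $|\nabla\chi|\le Ca\chi$, with $C$ independent of $a$. Apply Gronwall's inequality and let $a\to0$. We obtain
\[
\int u^p\,dV_{g(t)}\le\exp\Bigl(C(n,p)\int_0^tk(s)\,ds\Bigr)\int u^p\,dV_{\gh}\ .
\]
By \eqref{littleo}, for every $b>0$ the right side is at most $C_b\,t^b$ for $t\ge1$.

For large $t$, \eqref{littleo} and \eqref{noncollapse} show that the flow on $[t/2,t]$ has uniformly bounded geometry at the scale $\sqrt t$. Moser's mean value inequality for \eqref{usub} therefore gives
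\[
u(x,t)^p\le Ct^{-n/2}\sup_{t/2\le s\le t}\int u^p\,dV_{g(s)}\le C\,t^{-n/2+b}\ .
\]
Since $n/2>p(1+\mu)$, the result follows on taking $b$ small.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\noindent Take $\epsilon_n$ and $A_n$ from Proposition \ref{immortal}, and suppose that $T_M>A_n\rho^2$.

\medskip\noindent{\it Proof of Statement (i).} This is part of Proposition \ref{immortal}.

\medskip\noindent{\it Proof of Statement (ii).} The case $j=0$ is Proposition \ref{rate}. The other cases follow from it and the derivative estimates in Theorem \ref{shi}.

\medskip\noindent{\it Proof of Statement (iii).} By (ii), $\sup_M|\nabla^j\partial_tg|_{g(t)}$ is integrable over $[1,\infty)$ for every $j$. Integrating \eqref{RF} shows that the metrics $g(t)$ are uniformly equivalent and converge uniformly to a metric $g_\infty$. Integrating the evolution equations of the connection and its derivatives in the same way shows that the convergence is smooth.

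\medskip\noindent{\it Proof of Statement (iv).} The limit is flat by (ii). It is uniformly equivalent to $\gh$, so it is complete and has Euclidean volume growth. A complete flat manifold with Euclidean volume growth is a quotient of $\Rbb^n$ by a finite group of isometries acting freely. Such a group fixes the barycentre of any orbit, so it is trivial. \hfill$\Box$

\medskip\noindent{\it Proof of Corollary \ref{soliton}.} Normalize the soliton $(M,g)$ so that it generates the Ricci flow $g(t)=(1+t)\Phi_t^*g$, $t\ge0$, where the $\Phi_t$ are diffeomorphisms. Then $T_M=\infty$, and the first assertion follows from Theorem \ref{cone}(ii) and (iii). If the cone is Euclidean, then \eqref{littleo} gives
\[
\sup_M|\Rm|_g=\lim_{t\to\infty}(1+t)\sup_M|\Rm|_{g(t)}=0\ .
\]
So $g$ is flat with Euclidean volume growth, and we conclude as above. \hfill$\Box$

\appendix

\section{Hardy and Logarithmic Sobolev Inequalities on Conical Ends}

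\noindent We prove Proposition \ref{ineq}. The inequalities on the exact cone are known; compare \cite{Oz}. By approximation it suffices to treat smooth $\psi$ with compact support.

The scalar curvature of the cone is $R_\gamma=r^{-2}\bigl(R_h-(n-1)(n-2)\bigr)$. On each ray we use Hardy's inequality
\[
4\int_0^\infty\psi_r^2\,r^{n-1}dr\ge(n-2)^2\int_0^\infty\psi^2\,r^{n-3}dr\ ,
\]
and on each cross-section we use the definition of $\lambda(h)$. Together they give
\begin{equation}\label{A1}
Q_\gamma(\psi)\ge\bigl[(n-2)^2+\lambda(h)-(n-1)(n-2)\bigr]\int r^{-2}\psi^2\,dV_\gamma=\kappa\int r^{-2}\psi^2\,dV_\gamma\ .
\end{equation}
Since $|R_\gamma|\le Cr^{-2}$, it follows that
\begin{equation}\label{A2}
\int\bigl(|\nabla\psi|^2+r^{-2}\psi^2\bigr)\,dV_\gamma\le C\,Q_\gamma(\psi)\ .
\end{equation}

Apply the Sobolev inequality on each dyadic annulus, where its constant is the same by scaling, and sum over the annuli. With \eqref{A2} this gives $\|\psi\|^2_{L^{2n/(n-2)}}\le CQ_\gamma(\psi)$. If $\int\psi^2dV_\gamma=1$, then Jensen's inequality yields
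\[
\int\psi^2\log\psi^2\,dV_\gamma\le\frac n2\log\bigl(CQ_\gamma(\psi)\bigr)\le Q_\gamma(\psi)+C\ .
\]
Hence $\nu>-\infty$. Now apply \eqref{nu} to normalized dilates of $\psi$. With $V=\int\psi^2dV_\gamma$, we find for every $a>0$ that
\begin{equation}\label{A3}
\int\psi^2\log\psi^2\,dV_\gamma\le a\,Q_\gamma(\psi)+V\Bigl(\log V-\nu-c_n-\frac n2\log a\Bigr)\ .
\end{equation}

It remains to transfer these inequalities to an $(\epsilon,\rho)$-end. Write $dV_{\gh}=J\,dV_\gamma$ and $\tilde\psi=\psi\sqrt J$, so that $\tilde\psi^2dV_\gamma=\psi^2dV_{\gh}$. By \eqref{close},
\[
|\log J|+r\,|\nabla\log J|+r^2|R_{\gh}-R_\gamma|\le C\epsilon\ .
\]
Using \eqref{A2}, we obtain
\[
Q(\psi)\ge Q_\gamma(\tilde\psi)-C\epsilon\int\bigl(|\nabla\tilde\psi|^2+r^{-2}\tilde\psi^2\bigr)\,dV_\gamma\ge(1-C'\epsilon)\,Q_\gamma(\tilde\psi)\ ,
\]
where $C'$ depends only on $\gamma$. For small $\epsilon$, this and \eqref{A1} prove \eqref{hardy}. We also have
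\[
\int\psi^2\log\psi^2\,dV_{\gh}\le\int\tilde\psi^2\log\tilde\psi^2\,dV_\gamma+C\epsilon V\ .
\]
Applying \eqref{A3} to $\tilde\psi$ with $a=1-C'\epsilon$ proves \eqref{logsob} for small $\epsilon$. \hfill$\Box$

\end{document}
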